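# Optimal private distances on sparse and separable graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We release shortest-path distances under differential privacy, in a public graph with $n$ vertices, $m$ edges and private nonnegative weights. All distances from one source can be released with polylogarithmic error, in every graph and under pure privacy. All-pairs distances can be released with error $\tilde O(m^{1/4}/\varepsilon)$ in every graph, and with error $\tilde O(\sqrt p/\varepsilon)$ in graphs with separators of size $p$. Both bounds are optimal up to logarithmic factors. For general sparse graphs the best previous bound was $n^{1/3+o(1)}$. We also obtain error $\tilde O((nW)^{1/4})$ in every graph with weights at most $W$, and lower the pure-privacy bound for general graphs from $\tilde O(n^{2/3})$ to $\tilde O(\sqrt n)$. Our mechanisms do not run in polynomial time.

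## 1. Introduction

We use Sealfon's model [Sea]. The graph $G=(V,E)$ is public, simple, undirected and connected, with $n\ge2$. The weights $w\in\mathbb R_{\ge0}^E$ are private, and $d=d_w$ is their shortest-path distance.

A mechanism $\mathcal M$ is $(\varepsilon,\delta)$-DP if
$$\Pr[\mathcal M(w)\in O]\le e^\varepsilon\Pr[\mathcal M(w')\in O]+\delta$$
for every event $O$ whenever $\|w-w'\|_1\le1$. It is $\varepsilon$-DP, or pure, if $\delta=0$. This notion implies the single-edge privacy used in [DFLUZ, FLZ].

A mechanism has *error* $\alpha$ if, with probability at least $1-\beta$, all its estimates are within $\alpha$ of the truth. Throughout, $0<\varepsilon\le1$ and $0<\beta,\delta\le1/2$. The notation $\tilde O$ hides powers of $\log(n/\beta\delta)$, with $\delta$ omitted for pure privacy.

Call $G$ *$p$-separable* if every subgraph above a constant size has a set of at most $p$ vertices whose removal leaves components with at most a fixed fraction $\kappa<1$ of its vertices. This covers the recursively separable graphs of [DFLUZ] and all graphs of treewidth less than $p$.

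### Previous results

We omit the dependence on $\varepsilon$ here.

- Chen et al. [CGK+] and Fan, Li and Li [FLL] obtained all-pairs error $\tilde O(\sqrt n)$. Under pure privacy, [CGK+] obtained $\tilde O(n^{2/3})$.
- Dinitz, Fan, Liu, Upadhyay and Zou [DFLUZ] obtained $\tilde O(p)$ for recursively separable graphs, and $\tilde O(p^2)$ under pure privacy (see also [ETK]). For weights at most $W$ they obtained $\tilde O(h(nW)^{1/3})$ on $K_h$-minor-free graphs and $\tilde O(n^{1/4}\sqrt W)$ on grids.
- Fan, Liu and Zou [FLZ] recently obtained $n^{1/3+o(1)}$ on general graphs, $n^{1/4+o(1)}$ on planar graphs, and $\tilde O(k^{1/2+o(1)})$ for the distances among $k$ terminals. Their $n^{o(1)}$ factor is $\exp(O(\sqrt{\log n}))$. They report that C. Deng independently obtained $n^{1/3+o(1)}$.
- For small constant privacy and failure parameters, some $n$-vertex planar graphs require error $\tilde\Omega(n^{1/4})$. This is due to Bodwin et al. [BDG+]; see also [FLZ, Appendix A].

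### New results

**Theorem 1 (one source).** For every graph and source $s$, there is an $\varepsilon$-DP mechanism that releases $(d(s,v))_{v\in V}$ with error $O(\log^4 n\,\log(n/\beta)/\varepsilon)$.

We know of no earlier subpolynomial bound for this problem, even with $\delta>0$.

**Theorem 2 (all pairs).** All-pairs distances can be released under $(\varepsilon,\delta)$-DP with the following errors.

- **(a)** $\tilde O(m^{1/4}/\varepsilon)$ on every graph.
- **(b)** $\tilde O(\sqrt p/\varepsilon)$ on $p$-separable graphs.
- **(c)** $\tilde O(n^{1/3}/\varepsilon)$ on every graph.
- **(d)** $\tilde O\big((1+(\varepsilon Wn)^{1/4})/\varepsilon\big)$ on every graph with weights in $[0,W]$.
- **(e)** For weights in $[0,W]$, $\tilde O\big((1+(\varepsilon Wh^3n)^{1/5})/\varepsilon\big)$ on $K_h$-minor-free graphs and $\tilde O\big((1+(\varepsilon W\sqrt n)^{1/3})/\varepsilon\big)$ on grids.

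Under $\varepsilon$-DP, error $\tilde O(\sqrt n/\varepsilon)$ is possible on every graph, and $\tilde O(p/\varepsilon)$ on $p$-separable graphs.

Planar graphs have $m<3n$ and treewidth $O(\sqrt n)$. The planar lower bound therefore shows that (a) is optimal as a function of $m$, up to logarithmic factors. It shows the same for (b) at every $p\le\sqrt n$: attach leaves to a hard graph on $\Theta(p^2)$ vertices.

The table suppresses logarithms and $\varepsilon$.

| Setting | Previous | This paper |
|---|---|---|
| Any graph with $O(n)$ edges | $n^{1/3+o(1)}$ | $n^{1/4}$, optimal |
| Any graph, weights at most $W$ | $n^{1/3+o(1)}$, even for $W=1$ | $(nW)^{1/4}$ |
| Any graph, pure privacy | $n^{2/3}$ | $n^{1/2}$ |
| Separators of size $p$, pure privacy | $p^2$ | $p$ |
| Separators of size $p$ | $p$ | $p^{1/2}$, optimal |
| Planar graphs | $n^{1/4+o(1)}$ | $n^{1/4}$, optimal |
| Any graph | $n^{1/3+o(1)}$ | $\min\{m^{1/4},n^{1/3}\}$ |

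Combining the terminal mechanism of [FLZ] with the recursion of [DFLUZ] should give (b) and (e) up to $n^{o(1)}$ factors. We therefore regard Theorem 1, parts (a) and (d), and the pure bounds as the polynomial improvements. The earlier algorithms run in polynomial time, whereas ours minimize over exponentially large sets.

### Ideas and credit

The binary tree mechanism [DNPR, CSS] needs a public dyadic decomposition of the data. Here the natural decomposition comes from the shortest-path tree, which is private. We select a decomposition privately, one level at a time, scoring each choice by its best completion. Level $j$ takes $O(2^j\log n)$ bits to describe, and its score has sensitivity $O(2^{-j})$. Each level therefore costs only logarithmic error.

For all pairs we use boosting for queries [DRV]. About $m$ sampled distances suffice to learn $m$ edge weights well enough to predict most distances. After about $\sqrt m$ single-source releases, each edge influences only about $\sqrt m$ of the samples. Composition then gives error $m^{1/4}$.

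The idea of greedily covering influential locations and truncating the remaining distances is from [FLZ, Section 2.2]. We combine it with Theorem 1 and apply it to a private, changing distribution of pairs.

## 2. Privacy accounting

"Lipschitz in $w$" always refers to the $\ell_1$ norm. A *round* is a mechanism whose output densities $P_w$ have a common support and satisfy
$$|\ln P_w(z)-\ln P_{w'}(z)|\le\|w-w'\|_1\qquad\text{for all }w,w',z.$$
A round may depend on earlier outputs, which are public. Independent rounds that read disjoint sets of edges together form a single round.

**Lemma 3 (exponential mechanism [MT]).** Let $Z$ be a public finite nonempty set, and let each loss $\phi(z,w)$ be $\Delta$-Lipschitz in $w$. Choosing $z$ with probability proportional to $\exp(-\phi(z,w)/2\Delta)$ is a round. With probability at least $1-e^{-\lambda}$,
$$\phi(z,w)\le\min_{z'\in Z}\phi(z',w)+2\Delta(\ln|Z|+\lambda).$$

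We also need a variant of advanced composition [DRV]. Put
$$b=\frac{\varepsilon}{4\ln(2/\delta)}.$$

**Lemma 4.** Consider a mechanism that produces its transcript in finitely many steps. For neighbours $w,w'$, let $X_i$ be the log-likelihood ratio of step $i$ given the past, for $w$ against $w'$. Let $v_i=\mathbb E_w[X_i^2\mid\text{past}]$. Suppose that for every ordered pair of neighbours, $|X_i|\le b$ always and $\Pr_w[\sum_i v_i>b^2]\le\delta/2$. Then the mechanism is $(\varepsilon,\delta)$-DP.

*Proof.* Take expectations under $w$, conditional on the past. We use $e^x\le1+x+x^2$ for $|x|\le1$. Since $\mathbb E e^{-X_i}=1$, we get $\mathbb E X_i\le v_i$. For $t=1/(2b)\ge1$ it follows that
$$\mathbb E e^{tX_i}\le1+tv_i+t^2v_i\le e^{2t^2v_i}.$$
So $\exp(t\sum X_i-2t^2\sum v_i)$ has expectation at most 1. By Markov's inequality,
$$\Pr_w\Big[\sum X_i>\varepsilon,\ \sum v_i\le b^2\Big]\le e^{1/2-t\varepsilon}=\sqrt e\,\delta^2/4\le\delta/2.$$
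The likelihood ratio of the transcript thus exceeds $e^\varepsilon$ with probability at most $\delta$, which implies the claim. ∎

**Scaling.** Suppose a protocol with $T$ rounds estimates distances with error $A$. Run it on $\gamma w$ and divide its answers by $\gamma$. The error becomes $A/\gamma$, and each round has $|X_i|\le\gamma$. The result is $\varepsilon$-DP for $\gamma=\varepsilon/T$, and $(\varepsilon,\delta)$-DP for $\gamma=b/\sqrt T$.

## 3. Distances from one source

Let $\lambda\ge\ln(2n)$, $L=\lceil\log_2n\rceil+1$ and $A=136\lambda L^2$.

**Proposition 5.** For every source $s$ there is a protocol with at most $2L^2$ rounds that, for every $w$, outputs $y\in\mathbb R^V$ satisfying
$$d(s,v)\le y_v\le d(s,v)+A\qquad\text{for all }v$$
with probability at least $1-24ne^{-\lambda}$.

Theorem 1 follows by scaling, with $\lambda=\ln(24n/\beta)$.

### 3.1 Pairs that can be routed with low congestion

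A *routing* of a list of vertex pairs consists of one path for each pair, with every edge lying on at most two of the paths. Paths with no edges are allowed. The set of routings does not depend on $w$.

**Lemma 6.** Suppose a public list of $k$ pairs has a routing. Let $d_1,\dots,d_k$ be the distances of the pairs, and let $C$ be the minimum total length of a routing. One round outputs $\ell\in\mathbb R^k$ such that, with probability at least $1-(k+1)e^{-\lambda}$,
$$\ell_i\ge d_i\ \text{ for all }i,\qquad\sum_i(\ell_i-d_i)\le2\Big(C-\sum_id_i\Big)+36k\lambda.$$

*Proof.* For $x\in\mathbb R^k$ define
$$\Phi(x)=\min_{\text{routings }(P_i)}\ \sum_i\big[x_i+2(w(P_i)-x_i)_+\big].$$
Sample $x$ with density proportional to $e^{-\Phi(x)/8}$, and output $\ell_i=x_i+8\lambda$. The bounds below show that the density is well defined. Since $\Phi(x)$ is 4-Lipschitz in $w$, this is a round.

Write $\mathbf d=(d_i)$ and $g=C-\sum_i d_i$. Let $\mathbf a$ be the vector of path lengths in a shortest routing. The expression $x+2(a-x)_+=a+|x-a|$ is nondecreasing in $a$. Hence
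$$\|x-\mathbf d\|_1\ \le\ \Phi(x)-\sum_id_i\ \le\ g+\|x-\mathbf a\|_1 .$$
Therefore
$$\mathbb E\,e^{\|x-\mathbf d\|_1/16}\le\frac{\int e^{-\|x-\mathbf d\|_1/16}\,dx}{e^{-g/8}\int e^{-\|x-\mathbf a\|_1/8}\,dx}=2^ke^{g/8}.$$
With probability at least $1-e^{-\lambda}$, we get $\|x-\mathbf d\|_1\le2g+16k\ln2+16\lambda$. This gives the bound on the sum.

If $x_i\le d_i$, then the $i$th summand in $\Phi$ equals $2w(P_i)-x_i$ for every routing. In this region, decreasing $x_i$ by $8\lambda$ multiplies the density by exactly $e^{-\lambda}$. So $\Pr[\ell_i<d_i]\le e^{-\lambda}$ for each $i$. ∎

### 3.2 Dyadic decompositions

Let $N=2^{L-1}$, so that $n\le N<2n$. Fix a list $t_1,\dots,t_N$ that contains every vertex, with repetitions allowed.

For $K=2^k\le N$, consider the complete binary tree with levels $0,\dots,k$. A *labelling* assigns a vertex $v_x\in V$ to each internal node $x$, and distinct indices $a_x\in[N]$ to the leaves. For a leaf $x$, put $v_x=t_{a_x}$. The *pair of a node* $x$ is $(v_{\mathrm{parent}(x)},v_x)$, and the pair of the root is $(s,v_{\mathrm{root}})$.

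For a labelling, define:

- $I$, its set of $K$ leaf indices;
- $C_j$, the minimum total length of a routing of the $2^j$ pairs at level $j$, or $\infty$ if there is no routing;
- $D_j$, the sum of the distances of those pairs.

Each node at level $j$ lies above a $2^{-j}$ fraction of the leaves. Applying the triangle inequality along each root-to-leaf branch and averaging gives
$$\sum_j2^{-j}C_j\ \ge\ \sum_j2^{-j}D_j\ \ge\ \frac1K\sum_{a\in I}d(s,t_a).\tag{1}$$

**Lemma 7.** Every $K$-element set $I\subseteq[N]$ is the leaf set of a labelling with equality throughout (1).

*Proof.* Take a shortest-path tree rooted at $s$. Assign the indices of $I$ to the leaves from left to right, in depth-first preorder of their vertices. Label each internal node by the lowest common ancestor, in the shortest-path tree, of the leaf labels below it. Join each pair by its path in that tree.

Along a root-to-leaf branch, these paths concatenate to a shortest path from $s$. It remains to check that the paths at each level form a routing. This is trivial at level 0.

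Fix an edge of the shortest-path tree. The leaves whose labels lie below this edge form an interval $J$. The edge lies on the path of a non-root node $x$ exactly when the leaf interval of $x$ is contained in $J$ and that of its parent is not. At each level, at most two intervals meet $J$ without being contained in it. Each of these has at most one child contained in $J$. So the edge is used at most twice per level. ∎

### 3.3 Selecting a decomposition privately

Put $\eta=68\lambda L$. The next lemma finds approximately the $K$ worst overestimates in a public vector and corrects them on average.

**Lemma 8.** Let $y\in\mathbb R^N$ be public, let $\xi_a=y_a-d(s,t_a)$, and let $K=2^k\le N$. Write $\operatorname{top}_K(\xi)$ for the sum of the $K$ largest entries of $\xi$. In $2(k+1)$ rounds we can output a $K$-element set $I$ and numbers $(z_a)_{a\in I}$ with the following property. With probability at least $1-6Ke^{-\lambda}$, we have $z_a\ge d(s,t_a)$ for all $a\in I$, and
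$$\sum_{a\in I}\big(z_a-d(s,t_a)\big)+\Big(\operatorname{top}_K(\xi)-\sum_{a\in I}\xi_a\Big)\le K\eta.\tag{2}$$

*Proof.* Give each labelling the loss
$$\Psi=\sum_{j=0}^k2^{-j}C_j-\frac1K\sum_{a\in I}y_a.$$
By (1) and Lemma 7, $\min\Psi=-\operatorname{top}_K(\xi)/K$.

We choose the labels one level at a time, for $j=0,\dots,k$. At step $j$, the candidates are the assignments to level $j$ that, together with the levels already chosen, extend to a labelling of finite loss. This set is public, is nonempty by induction, and has size at most $N^{2^j}$. Apply Lemma 3 to the loss
$$\phi_j=\min_{\text{labels at levels }>j}\Big[\sum_{i\ge j}2^{-i}C_i-\frac1K\sum_{a\in I}y_a\Big].$$

The function $\phi_j$ is a minimum of public affine functions of $w$. In each of them, the coefficient of an edge lies between $0$ and $\sum_{i\ge j}2\cdot2^{-i}\le4\cdot2^{-j}$. So $\phi_j$ is $4\cdot2^{-j}$-Lipschitz. With probability at least $1-e^{-\lambda}$, the selected candidate has loss within
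$$8\cdot2^{-j}(2^j\ln N+\lambda)\le16\lambda$$
of the best.

The omitted terms $\sum_{i<j}2^{-i}C_i$ are the same for all candidates. Step $j$ therefore raises the minimum of $\Psi$ over the remaining labellings by at most $16\lambda$. The final labelling satisfies $\Psi-\min\Psi\le16\lambda L$.

Write $\Psi-\min\Psi=g_1+g_2+g_3$, where
$$g_1=\sum_j2^{-j}(C_j-D_j),\qquad g_2=\sum_j2^{-j}D_j-\frac1K\sum_{a\in I}d(s,t_a),\qquad g_3=\frac1K\Big(\operatorname{top}_K(\xi)-\sum_{a\in I}\xi_a\Big).$$
All three terms are nonnegative.

The labelling is now public, and every level has a routing. Apply Lemma 6 to each level, obtaining an upper bound $\ell_x$ on the distance of the pair of each node $x$. Let $z_a$ be the sum of the $\ell_x$ along the branch to the leaf with index $a$. Then $z_a\ge d(s,t_a)$, and
$$\frac1K\sum_{a\in I}\big(z_a-d(s,t_a)\big)\le2g_1+g_2+36\lambda L.$$
After adding $g_3$, the right side is at most $32\lambda L+36\lambda L=\eta$. This proves (2).

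The failure probability is at most $\sum_{j\le k}(2^j+2)e^{-\lambda}\le6Ke^{-\lambda}$. ∎

### 3.4 Proof of Proposition 5

Start with $y=0$. For $i=1,\dots,L$, apply Lemma 8 with $K_i=N/2^{i-1}$, and replace $y_a$ by $z_a$ for $a\in I$. This takes $L(L+1)\le2L^2$ rounds. All applications succeed with probability at least $1-12Ne^{-\lambda}\ge1-24ne^{-\lambda}$. Assume that they do.

We claim that after phase $i$, all errors $\xi_a$ are nonnegative and at most $K_i/2$ of them exceed $2i\eta$. In phase 1 we have $I=[N]$, so the claim follows from (2).

Let $i>1$. Let $\xi$ and $\xi'$ be the errors before and after phase $i$. Put $\theta=2(i-1)\eta$ and $X=\{a:\xi_a>\theta\}$. By induction, $|X|\le K_i=|I|$. We can therefore exchange the elements of $X\setminus I$ for equally many elements of $I\setminus X$, each of which has error at most $\theta$. This shows that
$$\operatorname{top}_{K_i}(\xi)-\sum_{a\in I}\xi_a\ \ge\sum_{a\in X\setminus I}(\xi_a-\theta).$$
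By (2),
$$\sum_a(\xi'_a-\theta)_+\le\sum_{a\in I}\xi'_a+\sum_{a\in X\setminus I}(\xi_a-\theta)\le K_i\eta.$$
So at most $K_i/2$ of the new errors exceed $\theta+2\eta$, which proves the claim.

Since $K_L=1$, all final errors lie in $[0,2L\eta]=[0,A]$. ∎

## 4. Separable graphs and general graphs

Say that a graph has *depth* at most $k$ if it can be erased in $k$ stages, each of which deletes at most one vertex from every remaining component. This is its treedepth. Deleting separators recursively shows that a $p$-separable graph has depth $O(p\log n)$.

**Proposition 9.** Suppose $V$ is publicly partitioned into connected clusters. Suppose each cluster has a centre within $\varrho$ hops, inside the cluster, of all its vertices. If the graph obtained by contracting the clusters has depth at most $k$, then all-pairs distances can be released with error

- $2\varrho\|w\|_\infty+\tilde O(\sqrt k/\varepsilon)$ under $(\varepsilon,\delta)$-DP;
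- $2\varrho\|w\|_\infty+\tilde O(k/\varepsilon)$ under $\varepsilon$-DP.

*Proof.* Follow the stages that erase the contracted graph. Just before a cluster is deleted, let $G'$ be the subgraph of $G$ induced by the clusters of its current component. Run Proposition 5 in $G'$ from the centre of that cluster, with $\lambda=\ln(24n^2/\beta)$.

The graphs $G'$ of one stage are disjoint, so their runs can share rounds. The whole protocol has at most $2kL^2$ rounds. There are at most $n$ runs, so all succeed with probability at least $1-\beta$.

For a pair $s,t$, output the minimum of $y_s+y_t$ over all runs whose graph contains both vertices. Every such value is at least $d(s,t)$.

For the upper bound, fix a shortest $s$–$t$ path $P$. Consider the first stage that deletes a cluster meeting $P$. The corresponding graph $G'$ contains that cluster and all of $P$. So this run gives
$$y_s+y_t\le d(s,t)+2\varrho\|w\|_\infty+2A.$$
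Scaling replaces $A$ by $A/\gamma$ and leaves the other terms unchanged. ∎

**Proof of Theorem 2(b) and its pure version.** Use singleton clusters, so that $\varrho=0$ and $k=O(p\log n)$. ∎

**Proof of Theorem 2(e).** We contract clusters as in [DFLUZ]. For an integer $r\ge0$, take a maximal set of centres at pairwise hop distance greater than $2r$. A breadth-first forest from the centres gives clusters with $\varrho\le2r$. If there are at least two centres, their radius-$r$ balls are disjoint and each has at least $r+1$ vertices. So there are at most $\max\{1,n/(r+1)\}$ clusters.

Every $K_h$-minor-free graph on $n'$ vertices has a set of $O(h^{3/2}\sqrt{n'})$ vertices whose removal leaves components of size at most $2n'/3$ [AST]. The contracted graph is $K_h$-minor-free, so its depth is $O(1+h^{3/2}\sqrt{n/(r+1)})$. Apply Proposition 9 with $r=\lfloor(h^3n)^{1/5}(\varepsilon W)^{-4/5}\rfloor$.

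For a grid, use square blocks of side $r+1$, truncated at the boundary. Again $\varrho\le2r$. The contracted graph is a grid whose shorter side is at most $1+\sqrt n/(r+1)$, so its depth is $\tilde O(1+\sqrt n/(r+1))$. Take $r=\lfloor n^{1/6}(\varepsilon W)^{-2/3}\rfloor$. ∎

**Noisy weights.** Let $\tilde w$ be $w$ plus independent Laplace noise of scale $2/\varepsilon$ on each edge. This release is $\varepsilon/2$-DP. With probability at least $1-\beta/3$,
$$\|\tilde w-w\|_\infty\le B:=(2/\varepsilon)\ln(3m/\beta).\tag{3}$$

**Proof of Theorem 2(c) and its pure version.** We use the hitting-set argument of [CGK+, FLL]. Release $\tilde w$. With the remaining privacy budget, run Proposition 5 from $k$ independent uniformly random sources, with total failure probability $\beta/3$.

For each pair $s,t$, output the minimum of the $k$ values $y_s+y_t$ and the $s$–$t$ distance under the weights $(\tilde w+B)_+$. If (3) holds and all runs succeed, each of these values is at least $d(s,t)$.

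Fix one shortest path for each pair. With probability at least $1-\beta/3$, every such path with more than $(n/k)\ln(3n^2/\beta)$ vertices contains a source. For those pairs, the error is $\tilde O(\sqrt k/\varepsilon)$, or $\tilde O(k/\varepsilon)$ under pure privacy. For the other pairs, the noisy weights give error $\tilde O(n/(k\varepsilon))$. Take $k=\lceil n^{2/3}\rceil$, or $k=\lceil\sqrt n\rceil$ under pure privacy. ∎

## 5. Error at most the fourth root of the description length

Parts (a) and (d) of Theorem 2 follow from a general statement.

**Theorem 10.** Let $\alpha\ge0$ and $H\ge1$ be public. Let $\mathcal F$ be a public nonempty family of functions $V^2\to\mathbb R$ with $\ln|\mathcal F|\le H$. There is a mechanism that is $(\varepsilon,\delta)$-DP on all inputs and has error
$$\alpha+O\Big(\frac{H^{1/4}}{\varepsilon}\log^7\frac{nH}{\beta\delta}\Big)$$
whenever some $f^*\in\mathcal F$ satisfies $\|f^*-d_w\|_\infty\le\alpha$.

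### 5.1 The mechanism

Let $\lambda=C\ln(nH/\beta\delta)$ for a sufficiently large absolute constant $C$. Define $L$ and $A$ as in Section 3, and let $R$ be the least odd integer above $8\ln n$. Put
$$M=\lceil80(H+\lambda)\rceil,\qquad T=\lceil\sqrt M\rceil,\qquad \gamma=\frac{b}{\sqrt{110RTL^2}},$$
$$\rho=24\lambda,\qquad c_0=\rho\ln(6T),\qquad\tau=2c_0+2A+1.$$
Note that $\tau\ge\rho\ge\lambda\ge1$.

We multiply $w$, $\mathcal F$ and $\alpha$ by $\gamma$ at the start, and divide the answers by $\gamma$ at the end. Until then, all symbols denote the scaled quantities. In particular, **neighbours satisfy $\|w-w'\|_1\le\gamma$.**

Let $\chi(z)$ equal 0 for $z\le\alpha+4\tau$, equal 1 for $z\ge\alpha+(R+4)\tau$, and be linear in between. The mechanism publishes $f_1,\dots,f_R\in\mathcal F$ in turn. For a pair $q\in V^2$, define
$$\psi_{i,q}(x)=\sum_{j<i}\chi(|f_j(q)-x|),\qquad Z_i=\sum_q e^{\psi_{i,q}(d(q))},\qquad\mu_i(q)=\frac{e^{\psi_{i,q}(d(q))}}{Z_i}.$$
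The function $\psi_{i,q}$ is public and $1/\tau$-Lipschitz. The distribution $\mu_i$ is private, and favours pairs on which the earlier functions were wrong.

The mechanism also maintains public bounds $u(q)$, initially $+\infty$. For a vertex $v$ and a pair $q=(s,t)$, put
$$c_v(q)=\big(d(s,v)+d(v,t)-d(s,t)\big)+\big(d(q)+\tau-u(q)\big)_+ .$$
Both terms are nonnegative. Thus $c_v(q)$ is small when $v$ is nearly on a shortest path for $q$ and $u(q)$ is not yet accurate. During iteration $i$, the *load* of $v$ is
$$\Lambda_v=\sum_q\mu_i(q)\,e^{-c_v(q)/\rho}.$$
Each $\ln\mu_i(q)$ is $2/\tau$-Lipschitz in $w$, and each $c_v(q)$ is 4-Lipschitz. So $-\rho\ln\Lambda_v$ is 6-Lipschitz.

For $i=1,\dots,R$, perform the following three steps.

1. **Cover.** Repeat the following $6T$ times. Choose $v$ by Lemma 3 with loss $-\rho\ln\Lambda_v$. Run Proposition 5 from $v$, obtaining $y$. Replace every $u(s,t)$ by $\min\{u(s,t),y_s+y_t\}$.
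2. **Sample.** Define $g_w(q)=\min\{d_w(q),u(q)-\tau\}$, and let $\nu_i(q)$ be the distribution proportional to $e^{\psi_{i,q}(g_w(q))}$. Publish $M$ independent samples $(q,Y)$, where $q\sim\nu_i$ and $Y=g_w(q)+\mathrm{Lap}(1)$.
3. **Fit.** Let $f_i\in\mathcal F$ minimize the largest value of $|f(q)-Y|$ over these $M$ samples.

Finally, output the median of $f_1(q),\dots,f_R(q)$ for every $q$.

### 5.2 Covering makes all loads small

Let $\mathcal E$ be the event that every use of Lemma 3 and Proposition 5 in a Cover step meets its guarantee. For every input, whether or not $f^*$ exists,
$$\Pr[\text{not }\mathcal E]\le6RT(24n+1)e^{-\lambda}\le\min\{\beta,\delta\}/2.$$

**Lemma 11.** Suppose all Cover steps through iteration $i$ meet their guarantees. Then, at Sample step $i$,
$$\max_v\Lambda_v\le1/T,\qquad |g_w-d_w|\le\tau,\qquad\mu_i/8\le\nu_i\le8\mu_i.$$

*Proof.* We have $u\ge d$, which gives the second claim. The exponents defining $\mu_i$ and $\nu_i$ then differ by at most 1. Since $e^2<8$, the third claim follows.

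Within an iteration, $\mu_i$ is fixed and $u$ only decreases, so loads only decrease. Suppose the first claim fails. Then $\max_v\Lambda_v>1/T$ before each of the $6T$ selections.

Each selection loses at most $12(\ln n+\lambda)\le\rho$, so the chosen vertex has $\Lambda_v>1/(3T)$. Pairs with $c_v(q)>c_0$ contribute at most $1/(6T)$ to this load. Hence the set $X=\{q:c_v(q)\le c_0\}$ has $\mu_i(X)>1/(6T)$.

Let $q\in X$. Before the update, $u(q)-d(q)\ge\tau-c_0>c_0+2A$. After the update, $u(q)-d(q)\le c_0+2A$. So the $6T$ sets $X$ are disjoint. Their total mass exceeds 1, a contradiction. ∎

**Lemma 12.** Let $w'$ be a neighbour of $w$, and put $\Delta_q=|g_w(q)-g_{w'}(q)|$, using the same public $u$ for both. If the conclusions of Lemma 11 hold for $w$, then
$$\mathbb E_{q\sim\nu_i}\Delta_q\le24\gamma/T.$$

*Proof.* All loads, distributions and values $c_v$ here refer to $w$. Fix an endpoint $v(e)$ of each edge $e$.

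Suppose $\Delta_q>0$. Then one of $d_w(q)$ and $d_{w'}(q)$ is below $u(q)-\tau$. These distances differ by at most $\gamma$, so $(d_w(q)+\tau-u(q))_+\le\gamma$.

Let $P$ be a shortest path for $q$ under whichever of $w,w'$ gives the smaller distance. Then
$$\Delta_q\le\sum_{e\in P}|w_e-w'_e|,\qquad w(P)\le d_w(q)+\gamma.$$
Every vertex $v$ of $P$ therefore has $c_v(q)\le2\gamma\le\rho$. It follows that
$$\Delta_q\le3\sum_{e\in E}|w_e-w'_e|\exp\big(-c_{v(e)}(q)/\rho\big).$$
This inequality also holds when $\Delta_q=0$. Averaging over $\mu_i$ gives at most $3\gamma\max_v\Lambda_v\le3\gamma/T$. Finally, use $\nu_i\le8\mu_i$. ∎

### 5.3 Privacy

We apply Lemma 4, treating each round and each individual sample as a step. The Fit steps and the final medians are post-processing.

The Cover steps use at most $6RT(1+2L^2)$ rounds. Each has log-likelihood ratio at most $\gamma$ in absolute value.

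Now consider one sample, and put $\bar\Delta=\mathbb E_{\nu_i}\Delta_q$. We always have $\Delta_q\le\gamma\le1$. The ratio of the normalizing constants of $\nu_i$ under $w'$ and $w$ has the form $\mathbb E_{\nu_i}e^{\zeta_q}$, with $|\zeta_q|\le\Delta_q$. This ratio is at least $e^{-\bar\Delta}$ by Jensen's inequality, and at most $1+2\bar\Delta$.

The unnormalized weight of $q$ and the Laplace density each change by a factor of at most $e^{\Delta_q}$. So the log-likelihood ratio $X$ of the sample satisfies
$$|X|\le2\Delta_q+2\bar\Delta\le4\gamma,\qquad\mathbb E X^2\le4\gamma\,\mathbb E|X|\le16\gamma\bar\Delta.$$

On $\mathcal E$, Lemma 12 bounds the last quantity by $384\gamma^2/T$. Using $M\le T^2$ and $L\ge2$, the sum of all conditional second moments on $\mathcal E$ is at most
$$\gamma^2R\big(6T(1+2L^2)+384M/T\big)\le110RTL^2\gamma^2=b^2.$$
Also $4\gamma\le b$, and $\mathcal E$ fails with probability at most $\delta/2$. Lemma 4 gives $(\varepsilon,\delta)$-DP.

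### 5.4 Accuracy

Assume that $f^*$ exists. Call a function $f$ *wrong on* $q$ if $|f(q)-d(q)|>\alpha+4\tau$. Condition on a history up to Sample step $i$ in which all Cover steps met their guarantees.

With probability at least $1-Me^{-\lambda}$, all Laplace variables in this step have absolute value at most $\lambda\le\tau$. Every sample then satisfies $|Y-d(q)|\le2\tau$. So $f^*$ fits the samples within $\alpha+2\tau$, and hence so does $f_i$. Thus $f_i$ is wrong on no sampled pair.

Suppose a fixed $f\in\mathcal F$ is wrong on a set of $\mu_i$-mass greater than $1/10$. That set has $\nu_i$-mass greater than $1/80$, so all $M$ samples miss it with probability at most $e^{-M/80}\le e^{-H-\lambda}$.

Take a union bound over $\mathcal F$ and over the iterations. The total failure probability, including that of $\mathcal E$, is at most $\beta/2+R(M+1)e^{-\lambda}\le\beta$. Outside this failure event, every $f_i$ is wrong on $\mu_i$-mass at most $1/10$. Therefore
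$$\frac{Z_{i+1}}{Z_i}=\mathbb E_{q\sim\mu_i}\,e^{\chi(|f_i(q)-d(q)|)}\le1+\frac{e-1}{10}\le e^{1/5}.$$

Since $Z_1=n^2$, every pair $q$ satisfies
$$\sum_{i=1}^R\chi(|f_i(q)-d(q)|)\le\ln Z_{R+1}\le2\ln n+R/5<R/2.$$
So more than half of the values $f_i(q)$ are within $\alpha+(R+4)\tau$ of $d(q)$, and so is their median.

In the original units, the error is at most $\alpha+(R+4)\tau/\gamma$. We have
$$R=O(\lambda),\qquad\tau=O(\lambda^3),\qquad 1/\gamma=O\big(\lambda^{5/2}(H+\lambda)^{1/4}/\varepsilon\big).$$
This proves Theorem 10. ∎

## 6. Sparse graphs and bounded weights

**Proof of Theorem 2(a).** Release the noisy weights $\tilde w$ of (3). Let $\mathcal F$ consist of the distance functions of all weight vectors
$$\hat w_e=(\tilde w_e+k_eB/n)_+,\qquad k_e\in\{-n,\dots,n\}.$$
This family is public, and $\ln|\mathcal F|\le m\ln(2n+1)$.

If (3) holds, some $\hat w$ is within $B/n$ of $w$ on every edge. Its distances are then within $B$ of $d_w$. Apply Theorem 10 with $\alpha=B$, privacy parameters $(\varepsilon/2,\delta)$ and failure probability $\beta/2$. ∎

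**Proof of Theorem 2(d).** We construct a small family $\mathcal F$ by region growing [Awe]. Small and large regions are treated separately, as in constructions of additive emulators [BV].

Put $r=n^{1/4}(\varepsilon W)^{-3/4}$. If $r<1$, then $(\varepsilon Wn)^{1/4}>n^{1/3}$ and part (c) suffices. So assume $r\ge1$.

*Pieces.* Repeat the following until no vertices remain. Pick a centre in the remaining graph, and let $U_i$ be its ball of hop radius $i$ in that graph. Take the least $i\ge0$ with $|U_{i+1}|\le(1+1/r)|U_i|$. Form a *piece* with vertex set $U_{i+1}$, containing all remaining edges incident to $U_i$. Call $U_i$ its core and $U_{i+1}\setminus U_i$ its rim. Delete the core.

The cores partition $V$, and the pieces partition $E$. The rim sizes sum to at most $n/r$. Since $(1+1/r)^i\le n$, we have $i\le2r\ln n$. So any two vertices of a piece are at distance at most
$$D=(4r\ln n+2)W.$$

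Call a vertex a *portal* if it belongs to some rim. Every vertex that lies in two pieces is a portal. Each portal lies in exactly one core, so the numbers of portals in the pieces sum to at most $J=2n/r$.

Call a piece *large* if it has more than $J^{1/3}$ portals, and *small* otherwise. There are at most $J^{2/3}$ large pieces. Let $S$ consist of all pairs of portals in a common small piece, together with all pairs of centres of large pieces. The set $S$ is public, and $|S|\le2J^{4/3}$.

*The family.* Form an auxiliary graph on $V$ with two kinds of edges:

- an edge of length $D$ between any two vertices of a common piece;
- an edge for each pair in $S$, with a length chosen from $\{0,W/n,2W/n,\dots,nW\}$.

Let $\mathcal F$ be the set of distance functions of all such graphs. Then $\ln|\mathcal F|\le2J^{4/3}\ln(n^2+1)$.

Let $f^*$ be obtained by giving each pair in $S$ its true distance, rounded up. No auxiliary edge is shorter than the true distance between its ends, so $f^*\ge d$. We show that $f^*\le d+6D+W$.

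Split a shortest $s$–$t$ path into maximal segments whose edges lie in one piece. The break points are portals. An interior segment in a small piece can be replaced by an edge of $S$, with no loss apart from rounding. The first and last segments can each be replaced by an edge of length $D$. If all segments lie in small pieces, the loss is at most $2D$.

Otherwise, let $x$ be the start of the first segment in a large piece, and let $x'$ be the end of the last such segment. Let $c$ and $c'$ be the centres of those two pieces. Replace the subpath from $x$ to $x'$ by the walk $x,c,c',x'$. Since $d(c,c')\le d(x,x')+2D$, this loses at most $4D$. Treating the remaining segments as before loses at most $2D$ more.

In both cases we use at most $n$ edges of $S$, so rounding adds at most $W$. This proves the bound on $f^*$.

Theorem 10 now gives error
$$\tilde O\Big(rW+\frac{1+(n/r)^{1/3}}{\varepsilon}\Big)=\tilde O\Big(\frac{1+(\varepsilon Wn)^{1/4}}{\varepsilon}\Big).\qquad∎$$

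## 7. What remains open

For dense graphs with unbounded weights, the optimal exponent of $n$ still lies between $1/4$ and $1/3$. By Theorem 2, a lower bound of $n^{1/4+c}$ for constant privacy parameters would need $\tilde\Omega(n^{1+4c})$ edges and weights as large as $\tilde\Omega(n^{4c})$. We also do not know whether Theorem 1 or Theorem 2(a) can be achieved in polynomial time.
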